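\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Fourier series which diverge almost everywhere in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strengthening Kolmogorov's example of a divergent Fourier series, we construct an integrable function on the circle such that every rearrangement of its Fourier series diverges unboundedly almost everywhere. The function may be taken real or in $H^1$, and in any prescribed class $L\varphi(L)$ with $\varphi(u)=o(\log\log u)$.
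\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\mathbb{R}/\Z$ and let $e_k(x)=e^{2\pi \mathrm{i}kx}$ for $k\in\Z$. Given $f\in L_1(\T)$ and a bijection $\sigma\colon\mathbb{N}\to\Z$, consider the rearranged Fourier series
\begin{equation}\label{eq: series}
\sum_{j=1}^\infty \hat f(\sigma(j))\,e_{\sigma(j)}(x).
\end{equation}
If $f\in L_2(\T)$, then \eqref{eq: series} converges almost everywhere (a.e.) for some $\sigma$. Garsia \cite{G} proved this shortly before Carleson \cite{C} showed that the natural order $0,1,-1,2,-2,\dots$ will do. The natural order also works in $L_p$ for $p>1$ \cite{H}, in $L\log L\log\log\log L$ \cite{A} and, according to the recent preprint \cite{OA}, in $L\log L$. It fails in $L_1$ by Kolmogorov's example \cite{K}, and Konyagin \cite{Ko1} showed that it fails in $L\varphi(L)$ whenever $\varphi(u)=o(\sqrt{\log u/\log\log u})$.

These examples leave open the possibility that another order, chosen to suit the function, restores convergence.

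\begin{question}\label{question}
Let $f\in L_1(\T)$. Must there be a bijection $\sigma$ for which \eqref{eq: series} converges a.e.?
\end{question}

Problems of this kind go back at least to Ul'yanov's survey \cite{U}, and as far as we know Question~\ref{question} has not been answered before. We show that the answer is negative. By Theorem~\ref{thm: main}, there is one function $f\in L_1(\T)$ such that, for every $\sigma$, the partial sums of \eqref{eq: series} are unbounded a.e. Such an $f$ exists in $L\varphi(L)$ whenever $\varphi(u)=o(\log\log u)$. We do not know whether this range is optimal, or what happens for the Walsh system.

The closest earlier result is due to Bochkarev \cite{B1}. For every uniformly bounded orthonormal system, and so for every rearrangement of $(e_k)$, he found an integrable function whose expansion diverges on a set of positive measure. There the function is chosen after the order. The same is true in Kolmogorov's rearrangement problem for general systems, recently solved by Lewko \cite{L}. In Question~\ref{question} the order is chosen after the function. Orders which depend on the function have mainly been studied for uniform convergence; see R\'ev\'esz \cite{R} and Konyagin \cite{Ko2}.

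Our lower estimate resembles an argument of Casazza, Dilworth, Kutzarova and Motakis \cite{CDKM}. Following Altshuler, they study a vector through its powers under a multiplication $\otimes$. Two properties of the powers matter: their pairing is multiplicative, and their coefficients are multinomially distributed. Powers of probability densities have analogous properties. In Section~\ref{sec: admissible} we find, in any ordering, many pieces of the Fej\'er kernel together with suitable dual functions. In Section~\ref{sec: powers} we turn the dual functions into densities and take their powers. This shows that a random polynomial of degree less than $N$ has large partial sums in any \emph{given} ordering, with a probability of failure that can be reduced to $\exp(-N^{1-o(1)})$.

There are far too many orderings to add up these probabilities. We therefore include one Fej\'er kernel of full weight in the random polynomial. An ordering with small partial sums must then keep the short pieces of this kernel small. In Section~\ref{sec: orderings} we prove that all such orderings together have at most $\exp(N^{1-\kappa})$ segments, for some $\kappa>0$. The final section combines the two estimates.

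\section{Notation and terminology}\label{sec: notation}

We refer to \cite{Z} for standard facts about Fourier series. The symbol $|\cdot|$ denotes cardinality for finite sets and Lebesgue measure for subsets of $\T$. The class $L\varphi(L)$ consists of the $f\in L_1(\T)$ with $\int|f|\varphi(|f|)<\infty$. We regard $L_2(\T)$ as a real Hilbert space, with $\langle u,v\rangle=\re\int u\bar v$. For finite $A\subset\Z$, let $S_Af=\sum_{k\in A}\hat f(k)e_k$.

Let $I_N=\{k\in\Z\colon |k|<N\}$. An \textit{ordering} is a linear order $\prec$ on $I_N$, and a \textit{segment} is a set of elements which are consecutive for $\prec$. We write
$$S^*_\prec f=\max\{|S_Af|\colon A \text{ is a segment of }\prec\}.$$
Let $w_k=1-|k|/N$ and, for $A\subset I_N$, let
$$g_A=\sum_{k\in A}w_ke_k.$$
Then $K_N=g_{I_N}$ is the Fej\'er kernel. It satisfies $\|K_N\|_1=1$ and $0\le K_N(x)\le\min(N,1/(4Nx^2))$ for $|x|\le1/2$.

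Throughout, $N$ is large, and four parameters depend on it. Let $L$ be the largest multiple of $16$ not exceeding $(\log N)^{1/11}$, let
$$J=\lceil \exp(3L^{10})\rceil,\qquad D=\frac{1}{112}\log\frac{L}{16},$$
and let $n$ be the largest multiple of $L$ not exceeding $N/(12J)$. As $N\to\infty$,
\begin{equation}\label{eq: parameters}
J=N^{o(1)},\qquad n=N^{1-o(1)},\qquad D\sim\frac{\log\log N}{1232}.
\end{equation}

Let $\Omega=\{\xi\in\mathbb{C}\colon|\xi|=1\}\times\T$ with its Haar probability measure. We write $\PP$ and $\E$ for probability and expectation, both on $\Omega$ and on $\Omega^n$. For a bounded real function $\alpha$ on $\Omega$, define its \textit{power} and its \textit{average} on $\Omega^n$ by
$$\alpha^{\otimes n}(\omega)=\prod_{j=1}^n\alpha(\omega_j),\qquad M\alpha(\omega)=\frac1n\sum_{j=1}^n\alpha(\omega_j).$$
(If $\Omega$ were finite and $\Omega^n$ were listed lexicographically, $\alpha^{\otimes n}$ would be the power $\alpha^n$ of \cite{CDKM}.) The first property that we need is
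\begin{equation}\label{eq: multiplicative}
\E(\alpha^{\otimes n}\beta^{\otimes n})=(\E(\alpha\beta))^n.
\end{equation}
If $\alpha$ is a probability density, then the coordinates are independent and identically distributed under $\alpha^{\otimes n}$. So Chebyshev's inequality gives the second property: for bounded real $u$ and $\lambda>0$,
\begin{equation}\label{eq: types}
\E\big(\alpha^{\otimes n}\,\mathbf{1}_{\{|Mu-\E(\alpha u)|\ge\lambda\}}\big)\le\frac{\E(\alpha u^2)}{n\lambda^2}.
\end{equation}

We also use two standard inequalities (see \cite{M}). By Hoeffding's inequality, the average of $t$ independent real random variables bounded in modulus by $b$ differs from its mean by more than $\lambda$ with probability at most $2\exp(-t\lambda^2/(2b^2))$. Next, let $\mathcal G,\mathcal B\subset\Omega^n$ be Borel sets such that each point of $\mathcal G$ differs from each point of $\mathcal B$ in at least $r$ coordinates. The bounded differences inequality, applied to the Hamming distance from $\mathcal G$, gives
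\begin{equation}\label{eq: concentration}
\PP(\mathcal G)\,\PP(\mathcal B)\le \exp(-r^2/n).
\end{equation}

For $\omega=((\xi_j,y_j))_{j=1}^n\in\Omega^n$, our polynomial is
$$P_\omega(x)=K_N(x)+\frac1n\sum_{j=1}^n\xi_jK_N(x-y_j).$$
The second term is a random form of Kolmogorov's polynomial (compare \cite{S,B1}). Note that $\|P_\omega\|_1\le2$, $\|P_\omega\|_\infty\le2N$, and
\begin{equation}\label{eq: partialsum}
S_AP_\omega(x)=g_A(x)+\frac1n\sum_{j=1}^n\xi_jg_A(x-y_j)\qquad(A\subset I_N).
\end{equation}
We call $\omega$ \textit{regular} if
\begin{equation}\label{eq: regular}
\max_{k\in I_N}\Big|\frac1n\sum_{j=1}^n\xi_je_{-k}(y_j)\Big|\le n^{-1/3}
\quad\text{and}\quad
\Big\|\sum_{j=1}^nK_N(\cdot-y_j)\Big\|_\infty\le N\log^2N.
\end{equation}

\begin{remark}\label{rem: regular}
The probability that $\omega$ is regular tends to $1$. Indeed, by Hoeffding's inequality for the real and imaginary parts, the first condition fails with probability at most $8N\exp(-n^{1/3}/8)$. For the second, divide $\T$ into $N$ equal arcs and put $r=\lceil\log N\rceil$. Since $n\le N$, the probability that some arc contains at least $r$ of the $y_j$ is at most $N/r!$, which tends to $0$. If no arc does, then the pointwise bound for $K_N$ shows that the sum is $O(N\log N)$.
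\end{remark}

\section{Admissible sets}\label{sec: admissible}

We call $A\subset I_N$ \textit{admissible} if $|A|\le n$ and there is a function $\theta$ on $\T$ such that
\begin{equation}\label{eq: admissible}
\|\theta\|_\infty\le1,\qquad n\|\theta\|_2^2\le L^2,\qquad \langle g_A,\theta\rangle\ge D.
\end{equation}
In particular, $\|g_A\|_1\ge D$. The next result is a version of the logarithmic lower bounds for Lebesgue functions due to Olevskii (see \cite{O}) and Bochkarev \cite{B2}. We prove it because we need the $L_2$ bound on $\theta$.

\begin{proposition}\label{prop: admissible}
Every ordering has $J$ pairwise disjoint admissible segments.
\end{proposition}

\begin{proof}
Cut the ordering into segments of $n$ elements and a remainder of fewer than $n$ elements. Call one of the former, $B$ say, \textit{heavy} if $\sum_{k\in B}w_k^2\ge n/4$. We have $\sum_{k\in I_N}w_k^2\ge2N/3$. The full segments which are not heavy contribute at most $N/2$ to this sum, and the remainder contributes at most $n$. Hence there are at least $N/(6n)-1\ge J$ heavy segments. It is enough to find an admissible segment inside each of them.

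Cut a heavy segment into consecutive segments $B_1,\dots,B_L$ of $a=n/L$ elements. Put $u_0=0$ and $u_l=a^{-1}g_{B_1\cup\dots\cup B_l}$. Then $|u_{l'}-u_l|\le|l'-l|$ pointwise. For $v\ge0$,
$$\sum_{d=1}^\infty\min\Big(1,\frac{4v^2}{d^2}\Big)\le\min\Big(4v,\frac{2\pi^2}{3}v^2\Big)\le7\min(v,v^2).$$
At a given point of $\T$, assign each pair $l<l'$ to a member of the pair at which $|u|$ is largest. We obtain
\begin{equation}\label{eq: pointwise}
\sum_{0\le l<l'\le L}\frac{|u_{l'}-u_l|^2}{(l'-l)^2}\le14\sum_{l=1}^L\min(|u_l|,|u_l|^2).
\end{equation}
By orthogonality, the integral of the left side is
$$\frac1{a^2}\sum_{j=1}^L\|g_{B_j}\|_2^2\sum_{0\le l<j\le l'\le L}\frac1{(l'-l)^2}.$$
Suppose that $L/16<j\le15L/16$. For each $d\le L/16$ the inner sum has $d$ terms with $l'-l=d$, so it is at least $\log(L/16)$. The sum of $\|g_{B_j}\|_2^2$ over these $j$ is at least $n/4-n/8=La/8$. Thus, integrating \eqref{eq: pointwise}, we find $l$ such that
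$$a\int\min(|u_l|,|u_l|^2)\ge\frac1{112}\log\frac L{16}=D.$$
Let $A=B_1\cup\dots\cup B_l$ and $\theta=u_l/\max(1,|u_l|)$. The left side of the last inequality equals $\langle g_A,\theta\rangle$. Moreover, $\|\theta\|_\infty\le1$ and $n\|\theta\|_2^2\le n\|u_l\|_2^2\le n^2/a^2=L^2$.
\end{proof}

\section{Powers of densities}\label{sec: powers}

In this section $A_1,\dots,A_J$ are pairwise disjoint admissible sets which do not depend on $\omega$, and
$$G_\omega=\max_{1\le i\le J}|S_{A_i}P_\omega|.$$
All estimates are uniform in the choice of these sets.

\begin{theorem}\label{thm: fixed}
Let $0<\delta,\eta<1$. For all sufficiently large $N$,
$$\PP\big(\omega\text{ is regular and }|\{x\colon G_\omega(x)\le D/32\}|\ge\delta\big)\le\exp(-N^{1-\eta}).$$
\end{theorem}

We shall deduce this from \eqref{eq: concentration} and an estimate at a single point.

\begin{proposition}\label{prop: onepoint}
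If $D\ge8$, then for every $x\in\T$,
$$\PP\big(G_\omega(x)\le D/16\big)\le\frac{1024}{D^2}+\frac2L.$$
\end{proposition}

To exploit \eqref{eq: multiplicative} we need dual functions whose inner products are seldom large. A lemma provides them.

\begin{lemma}\label{lem: centre}
Let $R\ge1$, and let $\theta_1,\dots,\theta_J$ be vectors in a real Hilbert space with $\|\theta_i\|^2\le R$. There exist $I\subset\{1,\dots,J\}$ with $|I|\ge e^{-2R^5}J$, and a vector $\theta$ in the convex hull of $0,\theta_1,\dots,\theta_J$, such that for every $i\in I$,
$$\|\theta_i-\theta\|^2\le R\quad\text{and}\quad
|\{i'\in I\colon(\theta_i-\theta,\theta_{i'}-\theta)>1/R\}|\le e^{-2R}|I|.$$
\end{lemma}

\begin{proof}
Start with $I=\{1,\dots,J\}$ and $\theta=0$, for which the first inequality holds. If the second fails for some $i\in I$, replace $I$ by the set on its left side, and replace $\theta$ by $\theta'=\theta+R^{-2}(\theta_i-\theta)$. For $i'$ in the new set,
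$$\|\theta_{i'}-\theta'\|^2\le\|\theta_{i'}-\theta\|^2-2R^{-3}+R^{-4}\|\theta_i-\theta\|^2\le\|\theta_{i'}-\theta\|^2-R^{-3}.$$
The new set is nonempty, and $\max_{i\in I}\|\theta_i-\theta\|^2$ has decreased by at least $R^{-3}$. So the process stops after at most $R^4$ steps. Each step retains a proportion at least $e^{-2R}$ of $I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: onepoint}]
Fix $x$ and let $\mathcal E=\{\omega\colon G_\omega(x)\le D/16\}$. For a bounded function $v$ on $\T$, define $\tilde v$ on $\Omega$ by $\tilde v(\xi,y)=\re(\xi v(x-y))$. Then
\begin{equation}\label{eq: covariance}
\E\tilde v=0\quad\text{and}\quad\E(\tilde v_1\tilde v_2)=\tfrac12\langle v_1,v_2\rangle.
\end{equation}
Put $u_i=\tilde g_{A_i}$ and $b_i=\re g_{A_i}(x)$. Then $\E u_i^2\le n/2$, and \eqref{eq: partialsum} gives
$$\re S_{A_i}P_\omega(x)=b_i+Mu_i(\omega).$$
If some $b_i<-D/8$, then $Mu_i\ge D/16$ on $\mathcal E$, and \eqref{eq: types} with $\alpha=1$ yields $\PP(\mathcal E)\le128/D^2$. So we may assume that $b_i\ge-D/8$ for all $i$. Then
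\begin{equation}\label{eq: onE}
Mu_i\le 3D/16\quad\text{on }\mathcal E\qquad(1\le i\le J).
\end{equation}

Choose $\theta_i$ for $A_i$ as in \eqref{eq: admissible}. Apply Lemma~\ref{lem: centre} with $R=L^2$ and the inner product $n\langle\cdot,\cdot\rangle$. We obtain $I$ and $\theta$ with
$$|I|\ge e^{R^5}\ge2R,\qquad\|\theta\|_\infty\le1,\qquad n\|\theta\|_2^2\le R.$$
The $g_{A_i}$ are orthogonal and $\|g_{A_i}\|_2^2\le n$, so Bessel's inequality gives $\sum_i\langle g_{A_i},\theta\rangle^2\le R$. Hence the set $I'=\{i\in I\colon\langle g_{A_i},\theta\rangle\le1\}$ has at least $|I|/2$ elements. For $i\in I'$, let
$$\alpha_i=1+\tfrac12(\tilde\theta_i-\tilde\theta),\qquad\text{and put}\qquad Z=\frac1{|I'|}\sum_{i\in I'}\alpha_i^{\otimes n}.$$
Each $\alpha_i$ is a probability density bounded by $2$, so $Z$ is a probability density on $\Omega^n$. We show that $Z$ gives little mass to $\mathcal E$ and that $Z$ is close to $1$.

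By \eqref{eq: covariance},
$$\E(\alpha_iu_i)=\tfrac14\langle g_{A_i},\theta_i-\theta\rangle\ge\frac{D-1}4\ge\frac{3D}{16}+\frac D{32},
\qquad\E(\alpha_iu_i^2)\le n.$$
Applying \eqref{eq: types} and \eqref{eq: onE}, and averaging over $i\in I'$, we get
\begin{equation}\label{eq: littlemass}
\E(Z\mathbf 1_{\mathcal E})\le1024/D^2.
\end{equation}
By \eqref{eq: multiplicative} and \eqref{eq: covariance}, and since $\E(\alpha_i\alpha_{i'})\ge0$,
$$\E(\alpha_i^{\otimes n}\alpha_{i'}^{\otimes n})
=\Big(1+\frac18\langle\theta_i-\theta,\theta_{i'}-\theta\rangle\Big)^n
\le\exp\Big(\frac n8\langle\theta_i-\theta,\theta_{i'}-\theta\rangle\Big).$$
The right side is always at most $e^R$. For each $i\in I'$, it exceeds $e^{1/R}$ for at most $2e^{-2R}|I'|$ indices $i'\in I'$. Therefore
$$\E Z^2\le e^{1/R}+2e^{-R}\le1+4/R,$$
and so $\E|Z-1|\le2/\sqrt R=2/L$. Together with \eqref{eq: littlemass}, this proves the proposition.
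\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fixed}]
Let $\mathcal B$ be the event in the statement. Let $\mathcal G$ be the set of regular $\omega$ for which $|\{G_\omega\le D/16\}|\le\delta/2$. By Proposition~\ref{prop: onepoint} and Fubini's theorem, $\E|\{G_\omega\le D/16\}|\to0$. Hence, by Markov's inequality and Remark~\ref{rem: regular}, $\PP(\mathcal G)\ge1/2$ for large $N$. We may also assume that $D\ge64$.

Suppose that $\omega\in\mathcal G$ and $\omega'\in\mathcal B$ differ in exactly $r$ coordinates, and put $Q=P_\omega-P_{\omega'}$. We have $G_\omega-G_{\omega'}\ge2$ on a set of measure at least $\delta/2$. Since the $A_i$ are disjoint,
$$\delta\le\int|G_\omega-G_{\omega'}|^2\le\sum_{i=1}^J\|S_{A_i}Q\|_2^2\le\|Q\|_2^2.$$
On the other hand, both points satisfy \eqref{eq: regular}, so
$$\|Q\|_2^2\le\|Q\|_1\|Q\|_\infty\le\frac{2r}n\cdot\frac{2N\log^2N}{n}.$$
Thus $r\ge\delta n^2/(4N\log^2N)$, and \eqref{eq: concentration} gives
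$$\PP(\mathcal B)\le2\exp\Big(-\frac{\delta^2n^3}{16N^2\log^4N}\Big).$$
The theorem follows because $n=N^{1-o(1)}$.
\end{proof}

\section{Orderings of the Fej\'er kernel}\label{sec: orderings}

Let $m=\lfloor N^{1/10}\rfloor$ and $0<\delta<1$. We call an ordering \textit{$\delta$-tame} if there is a set $F\subset\T$ with $|F|\ge\delta$ such that $|g_B|\le\log N$ on $F$ for every segment $B$ with $|B|\le m$. For example, the usual order of the integers is $\delta$-tame when $N$ is large. Let $\mathcal A_\delta$ be the collection of all sets which are segments of at least one $\delta$-tame ordering.

\begin{theorem}\label{thm: counting}
For all sufficiently large $N$, $|\mathcal A_\delta|\le\exp(N^{1-\delta/70})$.
\end{theorem}

The counting is done by the following lemma. It is a finite form of a classical consequence of Szeg\H{o}'s prediction theorem: a finitely valued stationary process with small prediction error has small entropy. See \cite{BSW} for a related use of this idea.

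\begin{lemma}\label{lem: prediction}
Let $0<\tau<1$, and let $W$ be a strictly positive trigonometric polynomial with $\exp\int\log W\le30\tau^3$. Let $\mathcal S_W$ be the set of all $s\in\{-1,1\}^{I_N}$ such that
$$\int\Big|\sum_{k\in I_N}s_kw_ke_k\Big|^2\,\frac1W\le3N.$$
Then $|\mathcal S_W|\le(2N)^{92\tau N}$.
\end{lemma}

\begin{proof}
Let $h$ be the outer function with $|h|^2=1/W$. Thus $h$ is bounded, $\hat h(k)=0$ for $k<0$, and $\hat h(0)=\exp(-\frac12\int\log W)$. For $k\in I_N$, the $k$th Fourier coefficient of $h\sum_js_jw_je_j$ is $\hat h(0)(s_kw_k-p_k)$, where
$$p_k=-\frac1{\hat h(0)}\sum_{j\in I_N,\ j<k}\hat h(k-j)s_jw_j.$$
By Parseval's identity, every $s\in\mathcal S_W$ satisfies
\begin{equation}\label{eq: errors}
\sum_{k\in I_N}|s_kw_k-p_k|^2\le\frac{3N}{\hat h(0)^2}\le90\tau^3N.
\end{equation}
Predict $s_k$ to be $1$ if $\re p_k\ge0$, and $-1$ otherwise. Let $E(s)$ be the set of $k$ at which the prediction is wrong. Since $p_k$ depends only on the signs $s_j$ with $j<k$, the set $E(s)$ determines $s$ recursively.

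For $k\in E(s)$ we have $|s_kw_k-p_k|\ge w_k$. By \eqref{eq: errors}, at most $90\tau N$ elements of $E(s)$ satisfy $w_k\ge\tau$. At most $2\tau N$ elements of $I_N$ satisfy $w_k<\tau$. So $|E(s)|\le92\tau N$, and $I_N$ has at most $(2N)^{92\tau N}$ subsets of this size or less.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: counting}]
Put $\varepsilon=m^{-1/2}$, $\tau=\varepsilon^{\delta/3}$ and $t=m^4$. Consider the functions $W=\Psi+2\varepsilon$, where $\Psi$ is an average of $t$ functions, each of which is either $0$ or $m\cos2\pi kx$ for some integer $0\le k<2N$. Let $\mathcal W$ consist of those $W$ which satisfy the hypotheses of Lemma~\ref{lem: prediction}. Then $|\mathcal W|\le(4N)^t$. We claim that each $A\in\mathcal A_\delta$ has the form
\begin{equation}\label{eq: representation}
A=\{k\colon s_k\ne s'_k\}\quad\text{for some }W\in\mathcal W\text{ and }s,s'\in\mathcal S_W.
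\end{equation}
Given the claim, Lemma~\ref{lem: prediction} yields $|\mathcal A_\delta|\le(4N)^{t+184\tau N}$. This proves the theorem, since $t\le N^{2/5}$ and $\tau\sim N^{-\delta/60}$.

Let $A$ be a segment of a $\delta$-tame ordering, with corresponding set $F$. Partition $I_N$ into at most $2N/m+3\le3N/m$ segments $B_i$, each with at most $m$ elements, in such a way that $A$ is a union of some of them. Let
$$\Phi=\frac1N\sum_i|g_{B_i}|^2.$$
This is a nonnegative polynomial of degree less than $2N$ with nonnegative Fourier coefficients. Since $\sum_kw_k=N$, for large $N$ we have
\begin{equation}\label{eq: Phi}
\int\Phi\le1,\qquad\sum_k\hat\Phi(k)=\Phi(0)\le m,\qquad\Phi\le\frac{3\log^2N}m\le\varepsilon\quad\text{on }F.
\end{equation}

We approximate $\Phi$ by Maurey's sampling method \cite{P}. Choose $k$ with probability $\hat\Phi(k)/m$ and take the function $m\cos2\pi kx$; with the remaining probability take $0$. The mean of this random function is $\Phi$. Let $\Psi$ be the average of $t$ independent copies. By Hoeffding's inequality, at each fixed point $|\Psi-\Phi|>\varepsilon/2$ with probability at most $2e^{-m/8}$. So, for large $N$, some choice of $\Psi$ satisfies $|\Psi-\Phi|\le\varepsilon/2$ at all the points $j/N^2$. As $|\Psi'-\Phi'|\le8\pi Nm$, it follows that $\|\Psi-\Phi\|_\infty\le\varepsilon$.

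Let $W=\Psi+2\varepsilon$, so that $\Phi+\varepsilon\le W\le\Phi+3\varepsilon$. We may assume that $4\varepsilon<1$. By \eqref{eq: Phi}, and using $\log W\le W$ off $F$,
$$\int\log W\le\delta\log(4\varepsilon)+\int W\le\delta\log(4\varepsilon)+2.$$
Hence $\exp\int\log W\le4e^2\varepsilon^\delta\le30\tau^3$, and $W\in\mathcal W$.

Finally, choose $s$ uniformly among the sign vectors which are constant on each $B_i$. The expected value of the integral defining $\mathcal S_W$ is $N\int\Phi/W\le N$. So $s\in\mathcal S_W$ with probability at least $2/3$. Let $s'$ be obtained from $s$ by changing the signs on $A$. Since $A$ is a union of some of the $B_i$, the vector $s'$ has the same distribution as $s$. Thus, with positive probability, both belong to $\mathcal S_W$. This proves \eqref{eq: representation}.
\end{proof}

\section{Divergence in every order}\label{sec: divergence}

We can now answer Question~\ref{question}. As usual, $H^1$ denotes the space of $f\in L_1(\T)$ with $\hat f(k)=0$ for $k<0$.

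\begin{theorem}\label{thm: main}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be nondecreasing, with $\varphi(u)=o(\log\log u)$ as $u\to\infty$. There exists $f\in H^1\cap L\varphi(L)$ such that, for every bijection $\sigma\colon\mathbb N\to\Z$,
$$\sup_{l\ge1}\Big|\sum_{j=1}^l\hat f(\sigma(j))e_{\sigma(j)}(x)\Big|=\infty\quad\text{for almost every }x.$$
The same conclusion holds for the real function $\re f$.
\end{theorem}

The function is assembled from the polynomials given by the next proposition.

\begin{proposition}\label{prop: polynomial}
Let $0<\delta<1$. For every sufficiently large $N$ there is a trigonometric polynomial $P$ of degree less than $N$, with $\|P\|_1\le2$ and $\|P\|_\infty\le2N$, such that for every ordering $\prec$,
$$|\{x\colon S^*_\prec P(x)\le10^{-5}\log\log N\}|<\delta.$$
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm: fixed}, with $\eta=\delta/100$, to each $J$-tuple of pairwise disjoint admissible members of $\mathcal A_\delta$. By Theorem~\ref{thm: counting} and \eqref{eq: parameters}, the union of the exceptional events has probability at most
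$$\exp\big(JN^{1-\delta/70}-N^{1-\delta/100}\big),$$
which tends to $0$. By Remark~\ref{rem: regular}, we may therefore fix a regular $\omega$ such that $P=P_\omega$ satisfies
\begin{equation}\label{eq: alltuples}
|\{x\colon\max_{i\le J}|S_{A_i}P(x)|\le D/32\}|<\delta
\end{equation}
for all these tuples simultaneously.

Suppose that, for some ordering, $S^*_\prec P\le D/32$ on a set $F$ with $|F|\ge\delta$. If $B$ is a segment with $|B|\le m$, then \eqref{eq: partialsum} and the first condition in \eqref{eq: regular} give
$$\|S_BP-g_B\|_\infty\le mn^{-1/3}\le1.$$
So $|g_B|\le D/32+1\le\log N$ on $F$. Thus $\prec$ is $\delta$-tame, and all its segments belong to $\mathcal A_\delta$. In particular, \eqref{eq: alltuples} holds for the segments supplied by Proposition~\ref{prop: admissible}. This contradicts $|F|\ge\delta$. It remains to note that $D/32\ge10^{-5}\log\log N$ for large $N$, by \eqref{eq: parameters}.
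\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We may assume that $\varphi\ge1$. For $r\ge1$, let $P_r$ be given by Proposition~\ref{prop: polynomial} with $\delta=1/(r+1)$ and $N=N_r$. We take $N_r$ so large that
$$c_r=\frac r{\log\log N_r}\quad\text{satisfies}\quad c_r\,\varphi(2^{r+1}N_r)\le4^{-r}.$$
Put
$$Q_r(x)=c_r\,e_{(4N_r+1)q_r}(x)\,P_r(4q_rx)\quad\text{and}\quad f=\sum_{r=1}^\infty Q_r,$$
where the positive integers $q_r$ are chosen inductively so that $4q_{r-1}$ divides $q_r$ for $r\ge2$ and
\begin{equation}\label{eq: q}
\sum_{r'<r}\sum_k|k|\,|\hat Q_{r'}(k)|\le q_r.
\end{equation}
The frequencies of $Q_r$ are positive and congruent to $q_r$ modulo $4q_r$. Since $\|Q_r\|_1\le2\cdot4^{-r}$, we have $f\in H^1$. For almost every $x$ there is an $r$ with $|f(x)|\le2^r|Q_r(x)|$. Therefore
$$\int|f|\varphi(|f|)\le\sum_r2^r\|Q_r\|_1\,\varphi(2^{r+1}N_r)\le2\sum_r2^{-r}<\infty.$$

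Let $u$ be either $f$ or $f+\bar f$. To recover the partial sums of $Q_r$ from those of $u$, define
$$T_rv(x)=\frac14\sum_{j=0}^3\mathrm i^{-j}\,v\Big(x+\frac j{4q_r}\Big).$$
Then $T_re_k=\lambda_ke_k$, where $\lambda_k=1$ if $k\equiv q_r$, and $\lambda_k=0$ if $k\equiv0$ or $k\equiv-q_r$, modulo $4q_r$. Also $|\lambda_k|=|\lambda_k-\lambda_0|\le3|k|/q_r$ for every $k$. So $T_r$ fixes each term of $Q_r$, and it annihilates each term of $\bar Q_r$ and of $Q_{r'}$ and $\bar Q_{r'}$ for $r'>r$. The terms with $r'<r$ are controlled by \eqref{eq: q}. Hence, for every finite $A\subset\Z$,
\begin{equation}\label{eq: extraction}
\|T_rS_Au-S_AQ_r\|_\infty\le6.
\end{equation}

Suppose that the conclusion fails for $u$ and some $\sigma$. Then there are $C<\infty$ and a set $F$ of positive measure such that $|S_Au|\le C$ on $F$ for all sets $A=\{\sigma(1),\dots,\sigma(l)\}$. Let
$$F_r=\bigcap_{j=0}^3\Big(F-\frac j{4q_r}\Big).$$
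Since $q_r\to\infty$, continuity of translation in $L_1$ gives $|F_r|\to|F|$. By \eqref{eq: extraction}, $|S_AQ_r|\le C+6$ on $F_r$ for all the above sets $A$.

Through the map $k\mapsto(4N_r+1+4k)q_r$, the bijection $\sigma$ induces an ordering $\prec$ of $I_{N_r}$. Each segment is a difference of two initial segments, so
$$S^*_\prec P_r(4q_rx)\le\frac{2C+12}{c_r}=\frac{2C+12}r\log\log N_r\qquad(x\in F_r).$$
The map $x\mapsto4q_rx$ preserves measure. Thus Proposition~\ref{prop: polynomial} gives $|F_r|<1/(r+1)$ for all large $r$. This contradicts $|F_r|\to|F|>0$.
\end{proof}

\begin{corollary}
There is a real function in $L_1(\T)$ whose Fourier series
$$\sum_{k=1}^\infty(a_k\cos2\pi kx+b_k\sin2\pi kx)$$
diverges unboundedly a.e.\ after every permutation of the indices $k$.
\end{corollary}

\begin{proof}
Take $\re f$ from Theorem~\ref{thm: main}. Given a permutation, enumerate $\Z$ by listing $0$ first and then the pairs $k,-k$ in the prescribed order. Each partial sum of the resulting complex series differs from a partial sum of the permuted real series by at most one term, and the terms are bounded.
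\end{proof}

\begin{remark}
The mode of divergence in Theorem~\ref{thm: main} cannot be strengthened to divergence in measure, because every Fourier series converges in measure in the natural order \cite{Z}. Nor can `almost every' be replaced by `every'. Indeed, let $f\in L_1(\T)$, let $x$ be a point at which its Fej\'er means converge, and put $z_k=\hat f(k)e_k(x)$. Then $z_k\to0$ and, for each real-linear functional $\ell$ on $\mathbb C$, the sums of the positive and of the negative parts of $\ell(z_k)$ are both finite or both infinite. By a theorem of Steinitz \cite{St}, these two conditions imply that some rearrangement of $\sum z_k$ converges.
\end{remark}

\end{document}
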